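\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\R}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\claim}[1]{\par\medskip\noindent\textbf{#1.}\enspace}
\title{On a Bipartite Graph Whose Tur\'an Exponent Does Not Exist}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a single bipartite graph $H$ for which $\log\ex(n,H)/\log n$ has no limit. Along a doubly exponential sequence of orders the Tur\'an number is $\Omega(n^\alpha)$, and between consecutive terms it falls below $n^{\alpha-\eta}$. Thus the Erd\H os--Simonovits conjecture on the growth of bipartite Tur\'an numbers fails even up to a factor $n^{o(1)}$. The lower bound comes from subgraphs of projective planes. For the upper bound we recover a finite field, and then a ring of polynomials, from an arbitrary dense $H$-free graph.
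\end{abstract}

\section{Introduction}

The \emph{Tur\'an number} $\ex(n,H)$ is the largest size of a graph of order $n$ with no subgraph isomorphic to $H$.

For a bipartite graph $H$ there are three questions of decreasing precision: whether $\ex(n,H)$ has the form $(c+o(1))n^\alpha$, the form $\Theta(n^\alpha)$, or the form $n^{\alpha+o(1)}$. Erd\H os and Simonovits conjectured that the first form always holds, with $c>0$ and $\alpha$ rational \cite[Conjecture~1.6]{FS}. They also asked about the second; see \cite{AB,CJ}. The third requires only that $\log\ex(n,H)/\log n$ converge. Its limit is the \emph{Tur\'an exponent} of $H$.

The first form is known for $K_{2,t}$ and $K_{3,3}$; see \cite{FS}. Sun and Yuan \cite{SY} recently established it for most Cartesian products of two stars, and stressed that convergence is a problem in its own right. In the converse direction, Bukh and Conlon \cite{BC} realized every rational exponent in $(1,2)$ by a finite family, and this has now been done with a single graph \cite{AB,CJ}. For hypergraphs the second form can fail, as shown by Ruzsa and Szemer\'edi \cite{RS} for a family and by Frankl and F\"uredi for a single hypergraph; see \cite{FG}. In those examples the loss is $n^{o(1)}$, so the exponent still exists.

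We answer all three questions in the negative.

\begin{theorem}\label{thm:main}
There is a bipartite graph $H$ such that
\[
\liminf_{n\to\infty}\frac{\log\ex(n,H)}{\log n}<\limsup_{n\to\infty}\frac{\log\ex(n,H)}{\log n}.
\]
\end{theorem}

\begin{theorem}\label{thm:precise}
There are a bipartite graph $H$, a rational $\alpha<3/2$, an integer $C\geq2$ and a real $\eta>0$ such that $\ex(n,H)\leq n^{\alpha+o(1)}$ and, with $n_j=C^{2^j}$ and $j$ large,
\[
\ex(2n_j,H)\geq n_j^{\alpha},\qquad
\ex(n,H)\leq n^{\alpha-\eta}\quad\text{for }n_j^{1.1}\leq n\leq n_j^{1.4}.
\]
\end{theorem}

The graph $H$ encodes finitely many forbidden patterns of cross-ratios. We show that a nearly extremal $H$-free graph has a neighbourhood that is essentially a dense subset of a finite field $F$ avoiding these patterns. The patterns force part of $F$ to behave like the polynomials over $\F_2$ of degree less than a power of two. This restricts $\log|F|$, and hence $\log n$, to a lacunary set. One parameter of $H$ is obtained by compactness, so we give no bound on its order.

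Section~2 contains the notation, the definition of $H$ and the lower bound. Section~3 proves the upper bounds, and indicates the earlier methods used at each step.

\section{Preliminaries and lower bounds}

An \emph{$l$-star} $(b;y_1,\ldots,y_l)$ is a vertex $b$, its \emph{centre}, with a list of distinct neighbours. Two $l$-stars $(b;y_1,\ldots,y_l)$ and $(b';x_1,\ldots,x_l)$ are \emph{perspective} if they are disjoint and every $y_ix_i$ is an edge. A \emph{chain} is a sequence of stars in which consecutive stars are perspective. Its length is the number of steps, and the $i$th leaves of its stars form a \emph{track}. A \emph{link} is a chain of $4$-stars whose interior stars are disjoint from each other and from the two ends.

We write $[x_1,x_2,x_3,x_4]$ for the cross-ratio. In the incidence graph of a projective plane over a field, each $4$-star has a cross-ratio. Perspective $4$-stars have the same cross-ratio, since their centres are a point and a line not through it.

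\subsection{Subsets of a finite field}

Fix a large integer $k\equiv11\pmod{42}$. The integer $M=(48k+4)/7$ is coprime to $k$. By Dirichlet's theorem there is a prime $D$ with $3D=kc+M$ for an integer $c\geq8k$. Put
\begin{equation}\label{eq:gamma}
\gamma=1-\frac{c+48/7}{D},\qquad\text{so that}\qquad 3-k(1-\gamma)=\frac4{7D}.
\end{equation}

Let $s$ be a large power of two, $r=2^{7s}$ and $E_0=\F_r$. Fix an irreducible polynomial of degree $7s$, and identify $E_0$ with the polynomials in $\F_2[t]$ of degree less than $7s$. Put $g_1=t^3$, $g_2=(t+1)^3+1$ and
\[
\Sigma=\{(a,\ a^2,\ ta,\ t^sa,\ a',\ a\circ g_1,\ a\circ g_2):\deg a<s\}\subseteq E_0^7,
\]
where $a'$ is the derivative. This is an $\F_2$-subspace of size $r^{1/7}$.

Fix a generator $\lambda$ of $\F_{2^D}$ and let $E=E_0(\lambda)$. In the basis $1,\lambda,\ldots,\lambda^{D-1}$, write the elements of $E$ as
\[
(x_0,u,y,z)\in E_0\times E_0^7\times E_0^c\times E_0^{D-8-c}.
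\]
For an $\F_2$-subspace $W\subseteq E_0$ and functions $\sigma,f$, define
\[
S_s=\{(x_0,u,y,z):u\in\Sigma+\sigma(z),\ y=f(x_0+W,u,z)\}.
\]
This set is a union of cosets of $W$, and $|S_s|=|E|^\gamma$. A \emph{subline} is a M\"obius image of $\PP(E_0)$ in $\PP(E)$. Any three points lie on exactly one subline, and every coset of $W$ lies in a subline.

\begin{lemma}\label{lem:set}
There is a constant $T$ such that, for all large $s$, we can choose $W,\sigma,f$ with the following properties.
\begin{enumerate}
\item[(i)] The intersection of $S_s$ with any subline meets at most $T$ cosets of $W$.
\item[(ii)] For distinct $x_1,\ldots,x_{600}\in\PP(E)$ and any $y_1,\ldots,y_{600}\in E$, at most $T$ M\"obius maps $g$ satisfy $gx_1=y_1$ and $gx_i\in y_i+W$ for all $i$.
\item[(iii)] If $X\subseteq\PP(E)$ has $k$ points, no four on a subline, then the M\"obius images of $X$ contained in $S_s$ together meet at most $T$ cosets of $W$.
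\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the kernel of a uniformly random linear map $E_0\to\F_2^{7s/4}$, so $|W|\geq r^{3/4}$. In (ii) we may assume $x_i=y_i$. Put $w_i=gy_i-y_i$, and let $V$ be the span of the $w_i$ belonging to boundedly many maps already selected. Suppose the $w_i$ of another map span at most eight dimensions modulo $V$. Then three of them are congruent modulo $V$. This leaves $O(1)$ possibilities for $g$ up to translation, and $gy_1=y_1$ fixes the translation. So, for large $T$, a failure of (ii) gives $j=2401D$ maps, each adding at least nine dimensions. Each map is determined by $w_2,w_3\in E_0$. The probability of failure is therefore at most $r^{600D+2j-9j/4}=o(1)$. Fix $W$ satisfying (ii).

Choose $\sigma$ and $f$ uniformly at random. There are at most $r^{3D}$ sublines, each with $r+1$ points, and $j$ points in distinct cosets lie in $S_s$ with probability at most $r^{-cj}$. This proves (i).

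A failure of (iii) gives a long sequence of images $gX\subseteq S_s$, each meeting a coset not met earlier. Condition on the earlier images lying in $S_s$. An image with $a\geq1$ new cosets and $a'$ new values of $z$ lies in $S_s$ with probability at most $r^{-ca-48a'/7}$. Each coset contains at most three points of $gX$. Call it \emph{double} if it contains at least two. The differences within two double cosets determine $g$ up to translation in at most two ways, since they give a quadratic equation through the cross-ratio. There are four cases.
\begin{itemize}
\item Three points lie in old cosets, or one does and there are two double cosets. There are $O(r^3)$ such maps.
\item No point lies in an old coset and there are two double cosets. There are $O(r^{D+2})$ such maps, and $a\geq(k+1)/3$.
\item Neither case above holds, and $a'<k$. There are $O(r^{2D+c+8})$ such maps, and $a\geq k-4$.
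\item We have $a=a'=k$. Up to translation by $W$ there are at most $r^{3D-3/4}$ maps, and the probability is $r^{-3D+4/7}$.
\end{itemize}
In each case the number of maps, modulo $W$, times the probability is $O(r^{-1/6})$. There are $O(r^{kD})$ choices of $X$, so the expected number of sequences of length $7kD$ tends to zero.
\end{proof}

\subsection{The graph $H$ and the lower bound in Theorem~\ref{thm:precise}}

A \emph{system} is a finite set $U$ with a relation $\R$ between $4$-tuples of distinct elements. A \emph{realization} is an injection from $U$ into some $S_s$ under which related tuples have equal cross-ratios. A system is \emph{$m$-realizable} if each subset of at most $m$ elements, with the induced relation, has a realization. Let $m$ be large, and list as $U_1,\ldots,U_p$ the systems with at most $m$ elements that have no realization.

A \emph{diagram} is a disjoint union of stars whose leaves are divided into \emph{points} and ordered triples called \emph{bases}. A base $a$ and a point $z$ of one star form a $4$-star $(a,z)$, called a \emph{value}. Certain pairs of values are declared \emph{joined}.

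Given values $X_1,\ldots,X_l,Y_1,\ldots,Y_l$, a \emph{transport} $\Pi(X_1,\ldots,X_l;Y_1,\ldots,Y_l)$ consists of new stars $T_{j,i}$ for $1\leq j\leq23$ and $1\leq i\leq l$. Each has two bases $a,a'$ and four points $w_1,w_2,w_3,z$. For $i>1$, join the six values $(a,w_e),(a',w_e)$ of $T_{j,i}$ to the corresponding values of $T_{j,1}$. Join $(a',z)$ in $T_{j,i}$ to $(a,z)$ in $T_{j+1,i}$. Finally, join $X_i$ to $(a,z)$ in $T_{1,i}$, and $Y_i$ to $(a',z)$ in $T_{23,i}$.

Our diagram has a \emph{main star}. Its points are the disjoint union of $U_1,\ldots,U_p$ and two further points $o,o'$, and it has a base $a_0$. Put $\nu_0=(a_0,o)$ and $\nu_p=(a_0,o')$, and let $\nu_1,\ldots,\nu_{p-1}$ be new $4$-stars. For each $j$ and each relation $(x_1,\ldots,x_4)\,\R\,(y_1,\ldots,y_4)$ of $U_j$, add two bases $a,a'$ to the main star, new $4$-stars $u_1,u_2,u_3,\zeta_1,\ldots,\zeta_4$, and the transports
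\begin{align}
&\Pi(\nu_{j-1},\nu_j;\ u_e,u_{e'})&&(1\leq e<e'\leq3),\label{eq:t1}\\
&\Pi(u_1,u_2,u_3,(a,x_i);\ u_1,u_2,u_3,\zeta_i)&&(1\leq i\leq4),\label{eq:t2}\\
&\Pi(\zeta_1,\ldots,\zeta_4;\ (a',y_1),\ldots,(a',y_4)).\label{eq:t3}
\end{align}
The graph $H$ is obtained by connecting each joined pair of values by a link of length $L$ with new interior vertices. Here $L$ is the even absolute constant of Lemma~\ref{lem:link}. Since $L$ is even, $H$ is bipartite.

\begin{proof}[Proof of the lower bound]
Take two copies of $S_s\times E$, and make $(x,y)$ in one adjacent to $(x',y')$ in the other when $y+y'=xx'$. This is a subgraph of the incidence graph of $\mathrm{PG}(2,E)$, and the first coordinate is a projective coordinate on each neighbourhood.

Suppose that it contains $H$, and identify each value with its cross-ratio. Joined values are equal. In $T_{j,i}$ a M\"obius map converts $(a,\cdot)$ into $(a',\cdot)$. This map is determined by its effect at $w_1,w_2,w_3$, so it does not depend on $i$. Hence each transport gives a single M\"obius map sending every $X_i$ to $Y_i$.

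Since $\nu_0\ne\nu_p$, we have $\nu_{j-1}\ne\nu_j$ for some $j$. Consider any relation of $U_j$. By \eqref{eq:t1} the values $u_1,u_2,u_3$ are distinct. Then \eqref{eq:t2} gives $\zeta_i=(a,x_i)$, and \eqref{eq:t3} gives $[x_1,\ldots,x_4]=[y_1,\ldots,y_4]$. The main star therefore supplies a realization of $U_j$, a contradiction.

Put $\alpha=1+\gamma/(1+\gamma)$ and $C=2^{7D(1+\gamma)}$. For $s=2^j$ our graph has $2n_j$ vertices and $n_j^\alpha$ edges.
\end{proof}

\section{Proofs of the main theorems}

Let $\eps_0$ be a sufficiently small absolute constant. We take $k$ so large that $1/\gamma<1+\eps_0$, and choose $m$ last.

In Sections 3.1--3.4, fix $0<\eps\leq\eps_0$ and a sequence of $H$-free bipartite graphs $G_i$ with $d_i^{2+\eps+o(1)}$ vertices and all degrees $d_i^{1+o(1)}$, where $d_i\to\infty$. Implicit constants in these sections are absolute.

We use Hrushovski's coarse dimension \cite{Hr}; see \cite[Section~2]{BB}. Take a nonprincipal ultraproduct of the universe of hereditarily finite sets, with symbols for $G_i$, $d_i$ and the sequence $(S_s)$. Write $G$ and $d$ for the limits. Cardinalities and choice functions are definable. For a definable set $X$, let $\delta(X)$ be the standard part of $\log_d|X|$. For finite tuples $a,Z$, let $\delta(a/Z)$ be the infimum of $\delta(X)$ over the $Z$-definable sets containing $a$. We need the following standard facts.
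\begin{itemize}
\item We have $\delta(a,b/Z)=\delta(a/b,Z)+\delta(b/Z)$. Thus $\delta$ and $I(a;b/Z)=\delta(a/Z)-\delta(a/b,Z)$ obey the rules of entropy and mutual information. Tuples are \emph{independent} over $Z$ when $I=0$.
\item A definable set contains a \emph{generic} element, one that attains its dimension over any given finite tuple. Likewise, $a$ has a \emph{conjugate} over $Z$: a tuple of the same type over $Z$ that is independent over $Z$ of any given finite tuple. We always take generic elements and conjugates with respect to everything chosen earlier.
\item A condition $\delta(a)\geq\mu$ is a countable conjunction of definable conditions, and the ultraproduct is countably saturated.
\end{itemize}
A vertex of $G$ has dimension at most $2+\eps$, and at most $1$ over a neighbour.

\subsection{Disjoint links}

Two perspective $4$-stars form a \emph{robust} pair over $Z$ if each vertex of either star has dimension at least $0.01$ over the other star and $Z$. The next proof adapts Janzer's count of cycles with a conflict \cite{Ja}, in a weighted form as in \cite{JS}.

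\begin{lemma}\label{lem:link}
There is an even absolute constant $L$ with the following property. If $X_0,\ldots,X_4$ is a chain of robust pairs over $Z$, then there is a link of length $L$ from $X_0$ to $X_4$ whose interior avoids any given finite set.
\end{lemma}

\begin{proof}
Suppress $Z$, and put $\eta=0.01$ and $q=10^4$. Call a link a \emph{block} if, for each of its ends, every vertex outside that end has dimension at least $\eta$ over it.

\claim{Claim}The ends of a block $B$ of length $l\leq3$ are connected by a link of length $(2q-1)l$ whose interior avoids any given finite set.

\smallskip\noindent\emph{Proof of Claim.} Suppose some set of size $u$ meets all such interiors. Let $P$ be the first end of $B$. Then $B$ lies in a definable set of links of length $l$, each obstructed by a set of size $u$, with the following bounds. There are at most $d^{\delta(P)+\eta/4}$ first ends, and at most $d^{\delta(B/P)-3\eta/4}$ members share a given first end and a given further vertex. The analogous bounds hold for last ends. The set has at least $d^{\delta(B)-o(1)}$ members.

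Colour the vertices of $G$ red or blue at random. Keep the members that are red and whose chosen obstruction is blue outside the member. For some colouring a positive proportion is kept. Regard them as the edges of a bipartite multigraph on the first and last ends. Repeatedly delete first ends of degree less than $d^{\delta(B/P)-\eta/2}$, and likewise last ends. A nonempty multigraph on at most $d^7$ nodes remains. At each node $x$, any vertex of $G$ outside $x$ lies in at most a $d^{-\eta/4}$ fraction of the edges.

Give an edge $xx'$ weight $(\deg x\deg x')^{-1/2}$. Let $\Theta$ be the weighted adjacency matrix and $w_j=\operatorname{tr}\Theta^j$. Then $w_{2q}\geq1$, so H\"older's inequality gives $w_{2q-2}\leq d^{7/q}w_{2q}$.

Consider a closed walk of length $2q$ that repeats a vertex of $G$. After rotation or reflection it starts with an edge $e=x_1x_2$ having a vertex outside $x_2$ that recurs within the next $q$ steps. Let $b(e,z)$ be the weight of the walks of length $q$ from $x_2$ to $z$ containing such a vertex. Then $b(e,z)\leq\Theta^q(x_2,z)$, and its average over the edges $e$ at $x_2$ is $O(d^{-\eta/4})\Theta^q(x_2,z)$. By Cauchy--Schwarz, the weight of these closed walks is at most
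\[
\Bigl(\sum_{e,z}\frac{b(e,z)^2}{\deg x_2}\Bigr)^{1/2}
\Bigl(\sum_{e,z}\frac{\Theta^{q-1}(x_1,z)^2}{\deg x_1}\Bigr)^{1/2}
=O\bigl(d^{-\eta/8+7/(2q)}\bigr)w_{2q}=o(w_{2q}).
\]
Hence some closed walk repeats no vertex. Deleting one of its edges leaves a red link that avoids the obstruction of that edge. This contradiction proves the claim.

\smallskip
For $i=1,2,3$, let $X_i'$ be a conjugate of $X_{i-1}$ over $X_i$. By independence,
\[
(X_0,X_1,X_1'),\quad(X_1',X_1,X_2,X_2'),\quad(X_2',X_2,X_3,X_3'),\quad(X_3',X_3,X_4)
\]
are blocks. The stars $X_i'$ avoid each other, the two ends and the given finite set. Apply the claim to each block in turn, and take $L=10(2q-1)$.
\end{proof}

\subsection{Codegree estimates}

\begin{lemma}\label{lem:codegree}
Every path $uvw$ in $G$ with $\delta(u,v,w)\geq3.999$ satisfies $\delta(v/u,w)=0$.
\end{lemma}

\begin{proof}
We work over a finite tuple of parameters, which we suppress. Given a path $byxb'$, take four conjugates $(y_i,x_i)$ of $(y,x)$ over $(b,b')$. Put $X=(b;y_1,\ldots,y_4)$, $Y=(b';x_1,\ldots,x_4)$ and $J=I(y;b'/b)$. Independence gives
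\begin{equation}\label{eq:theta}
\delta(b'/X)\geq\delta(b'/b)-4J,\qquad
\delta(x_i/X)\geq\max\{\delta(x/b,y,b'),\ \delta(x/b,y)-3J\},
\end{equation}
and the symmetric inequalities over $Y$. The leaves are distinct when $x$ and $y$ have positive dimension over $(b,b')$.

\claim{Claim}If $(X,Y)$ is robust, then $\delta(y/b,x,b')=\delta(x/b,y,b')=0$.

\smallskip\noindent\emph{Proof of Claim.} By symmetry, suppose $\delta(y/b,x,b')>0$. The $y_i$ are independent and of positive dimension over $(b,Y)$. For $i=1,\ldots,4$ in turn, replace $y_i$ by a large finite set $C_i$ of its conjugates over $b$, $Y$ and the other three current sets. The sets remain independent, and every transversal has the type of $(y_1,\ldots,y_4)$ over $(b,Y)$. Map the stars of the diagram to different conjugates of $(b,C_1,\ldots,C_4)$ over $Y$; these are disjoint. Send the $i$th member of each base into $C_i$ and every point into $C_4$. Each value then forms a robust pair with $Y$. Lemma~\ref{lem:link} completes a copy of $H$, which proves the claim.

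\smallskip
Suppose first that all paths as in the lemma have $\delta(v/u,w)<0.49$. Let $byx$ be such a path, and let $b'$ be a generic neighbour of $x$. Then $\delta(b,y,x,b')\geq4.999$ and $\mu=\delta(x/b,y,b')<0.49$. Since $\delta(b,b')\leq4.002$, we have $J\leq\mu+0.003$. By \eqref{eq:theta},
\[
\delta(b'/X)\geq4\delta(b,y,b')-3\delta(b,b')-\delta(b)-4>0.02,\qquad
\delta(x_i/X)\geq\max\{\mu,\,0.989-3\mu\}>0.2.
\]
The symmetric bounds also hold. The claim gives $\delta(y/b,x)=\delta(y/b,x,b')=0$, as required.

It remains to exclude a path $uxy$ as in the lemma with $\delta(x/u,y)\geq0.49$. For the edge $xy$ over the current parameters, write
\[
\iota=I(x;y),\qquad p=\delta(x/y),\qquad q=\delta(y/x).
\]
Over $u$ we have $\iota\leq0.51$, $p\geq0.49$ and $q\geq0.99$. Let $b$ be a conjugate of $x$ over $y$, and $b'$ a conjugate of $y$ over $x$. Put $J_1=I(y;b')$ and $J_2=I(x;b)$. Then $\delta(x/b,y,b')=p-\iota+J_1$ and $\delta(y/b,b')\geq q-J_1$, and \eqref{eq:theta} gives
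\[
\delta(b'/X)\geq\iota+q-4J_1,\qquad
\delta(x_i/X)\geq\max\{p-\iota+J_1,\ p-3J_1\}\geq p-\tfrac34\iota.
\]
Suppose that $p,q\geq\frac34\iota+0.01$ and $\max\{p,q\}>\iota$, as is true initially. If both $\iota+q-4J_1$ and $\iota+p-4J_2$ are at least $0.01$, then $(X,Y)$ is robust, contrary to the claim.

If $\iota+q-4J_1<0.01$, add $b'$ to the parameters. The new values are
\[
\iota_1=\iota-J_1<(3\iota-q+0.01)/4,\qquad p_1=p-\iota_1,\qquad q_1=q.
\]
The other case is symmetric. Put $\omega=\min\{p,q\}-\iota$. After the first step $\omega\geq0.2$, and each later step gives $\omega_1\geq\frac32\omega-0.005$. Our assumptions on $p,q$ therefore persist, and eventually $\omega>1$. This is impossible.
\end{proof}

\subsection{Realizations of neighbourhoods}

Perspective $l$-stars $X,Y$ with centres $b,b'$ form an \emph{$\eta$-good} pair if $\delta(X,b')$ and $\delta(Y,b)$ are at least $4+l-\eta$. Deleting a track preserves this property. Over $X$, the centre $b'$ has dimension at least $2-\eta-\eps$, so each leaf of $Y$ has dimension at least $1-\eta-\eps$. In particular, good pairs of $4$-stars are robust when $\eta$ is small.

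Consider a chain of $\eta$-good pairs of bounded length, with $\eta\geq\eps$. Call it \emph{free} if each star is independent of the earlier ones over its predecessor. This condition is invariant under reversal, and a single pair is free. Start from any star of a free chain and add the centres outwards; each adds $2-O(\eta)$ to the dimension. Hence every leaf has dimension $1-O(\eta)$ over all the centres. We may therefore adjoin boundedly many conjugates of a track over the centres, and all pairs remain $O(\eta)$-good. We call these \emph{new tracks}.

\begin{lemma}\label{lem:real}
For every vertex $v$ there is a $v$-definable relation $\R$ such that $(N(v),\R)$ is $m$-realizable and $\R$ relates any two $4$-stars centred at $v$ that are connected by a chain of four $\sqrt\eps$-good pairs.
\end{lemma}

\begin{proof}
Put $\eta=\sqrt\eps$, and write \emph{good} for $O(\eta)$-good. Call a star \emph{regular} if it belongs to a good pair.

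\claim{Claim 1}Any two $2$-stars centred at $v$ of dimension at least $4-O(\eta)$ are connected by a chain of $18$ good pairs.

\smallskip\noindent\emph{Proof of Claim 1.} Let $v_0v_1v_2v_3$ be a path of dimension at least $5-O(\eta)$. Over $(v_0,v_3)$ the pair $(v_1,v_2)$ has dimension $1-O(\eta)$. By Lemma~\ref{lem:codegree}, so does each of $v_1,v_2$. Take conjugates $(v_1',v_2')$ and $(v_1'',v_2'')$ over $(v_0,v_3)$. Any two of the three paths form a hexagon of dimension $6-O(\eta)$, and Lemma~\ref{lem:codegree} applies to all its paths of length two. Its antipodal $2$-stars therefore form good pairs. This gives the chain
\[
(v_1;v_0,v_2),\quad(v_2';v_1',v_3),\quad(v_1'';v_0,v_2''),\quad(v_2;v_1,v_3).
\]
Consequently $(v;y_1,y_2)$ and $(v;y_3,y_2)$ are both at distance three from $(y_2;v,w)$, where $w$ is a generic neighbour of $y_2$. So either leaf can be changed in six steps. For a generic $z\in N(v)$, pass from $(y_1,y_2)$ to $(z,y_2)$, then $(z,y_4)$, then $(y_3,y_4)$. This proves Claim 1.

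\smallskip
A \emph{weak copy} of part of the diagram maps each star injectively to a star of $G$. Different stars may overlap. The main star is centred at $v$, all other stars are regular, and joined values are equal or form a good pair.

\claim{Claim 2}Let $Z,Z'$ be stars at $v$, each with at most four leaves, connected by a chain of at most $18$ good pairs. Suppose that $Z$ and $Z'$ remain regular when triples $a$ and $a'$, respectively, are added. If $z_i\in Z$ and $z_i'\in Z'$ lie on the same track, with repetitions allowed, then the transport from the values $(a,z_i)$ to the values $(a',z_i')$ has a weak copy.

\smallskip\noindent\emph{Proof of Claim 2.} Let $Z^*$ be the part corresponding to $Z$ in a good partner of $Z\cup a$, and define $Z'^*$ similarly. Begin the chain with a step to a conjugate of $Z^*$ over $Z$ and a step back, and end it in the same manner. By backtracking we obtain a chain $Z_1,\ldots,Z_{23}$. Put $Z_1^*=Z^*$ and $Z_{23}^*=Z'^*$. For other $j$, let $Z_j^*$ be a conjugate of $Z_{j-1}$ over $Z_j$.

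Each chain $Z_j^*,Z_j,Z_{j+1},Z_{j+1}^*$ is free. Three new tracks on it provide the second base at $Z_j$ and the first base at $Z_{j+1}$. Three new tracks on $(Z_j,Z_j^*)$ provide $w_1,w_2,w_3$. All these leaves extend $(Z_j,Z_j^*)$ to a good pair. Map $T_{j,i}$ to these two bases, these three points and the leaf of $Z_j$ on the track of $z_i$. This proves Claim 2.

\smallskip
Let $\R_0$ be the relation given by chains of four $\eta$-good pairs. It is a countable intersection of $v$-definable relations. By saturation, it suffices to show that no $U_j$ embeds in $(N(v),\R_0)$ with its relations preserved.

Suppose that $U_{j_0}$ does. We extend this embedding to a weak copy of the whole diagram. For each relation of $U_{j_0}$, take $a$ and $a'$ from new tracks on the first and last pairs of its chain. Take all remaining leaves of the main star from new tracks on one good pair at $v$. Set $\nu_j=(a_0,o)$ for $j<j_0$ and $\nu_j=(a_0,o')$ for $j\geq j_0$.

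For a relation of $U_{j_0}$, set $u_e=(a,x_e)$ and $\zeta_i=(a,x_i)$. Apply Claim 2 to \eqref{eq:t1} with a chain from Claim 1, to \eqref{eq:t2} with the trivial chain, and to \eqref{eq:t3} with the given chain.

For a relation of any other $U_j$, set $u_1=u_2=u_3=(a,o)$ and $\zeta_i=(a,y_i)$. Since $\nu_{j-1}=\nu_j$, a single track of a chain from Claim 1 serves for \eqref{eq:t1}. A chain from $(o,x_i)$ to $(o,y_i)$ serves for \eqref{eq:t2}, and the trivial chain serves for \eqref{eq:t3}.

Now replace each star other than the main star by a conjugate of its good partner over it. Do this once or twice, so that its centre lies on the same side of $G$ as $v$. The stars become disjoint, and joined values are connected by chains of two or four robust pairs. Lemma~\ref{lem:link} gives a copy of $H$, a contradiction.
\end{proof}

\subsection{Coordinates in a finite field}

Let $(N,\R)$ be an $m$-realizable system. A \emph{term} is a rational function over $\F_2$ in the elements of $N$. An equation between terms is \emph{forced} by $U\subseteq N$ if $U$ contains its variables and, in every realization of $U$, both sides are defined and equal. Without further qualification, \emph{forced} means forced by $O(1)$ elements. Since $m$ is large, we may reason with boundedly many forced equations inside a single realization.

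A \emph{chart} of complexity $\kappa$ consists of a set $A\subseteq N$, a finite field $F$, an injection $\psi:A\to\PP(F)$ and terms $\langle\xi\rangle$ of degree at most $\kappa$ for $\xi\in F$. We require that each of the equations
\[
\langle1\rangle=1,\quad\langle\xi+\xi'\rangle=\langle\xi\rangle+\langle\xi'\rangle,\quad
\langle\xi\xi'\rangle=\langle\xi\rangle\langle\xi'\rangle,\quad
[a_1,\ldots,a_4]=\langle[\psi a_1,\ldots,\psi a_4]\rangle,
\]
for distinct $a_i\in A$, be forced by at most $\kappa$ elements. Related tuples in $A$ then have equal cross-ratios in $F$.

The next lemma is a local version of the sum--product argument of Bourgain, Katz and Tao \cite{BKT}. It also uses dependent random choice \cite{FoS} and the method of popular differences \cite[Chapter~2]{TV}.

\begin{lemma}\label{lem:chart}
Let $\eta>0$ be small and $n=|N|$ large. Fix $b,x_1,x_2\in N$ and $U\subseteq N$. Suppose that at least $n^{3-\eta}$ quadruples $(p,q,x,x')$ with $q\in U$ satisfy $(b,x_1,x_2,x)\,\R\,(b,p,q,x')$. Then there is a chart of complexity $O(1)$ on a set $A\cup\{b\}$, with $A\subseteq U$, $|A|\geq n^{1-O(\eta)}$ and $|F|\leq n^{1+O(\eta)}$.
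\end{lemma}

\begin{proof}
Write $\lesssim$ for an inequality up to a factor $n^{O(\eta)}$, and put $\bar a=1/(a-b)$. Identify $\ell=(p,q)$ with the affine map sending $\bar x_1,\bar x_2$ to $\bar p,\bar q$. The pairs $(x,x')$ occurring with $\ell$ form a partial injection, on which $\ell(\bar x)=\bar x'$ is forced. At least $n^{2-\eta}/2$ maps have at least $n^{1-\eta}/2$ such pairs. Consider only these maps.

The \emph{size} of a family of terms, or of affine maps, is the least number of classes in a partition whose classes consist of members forced to be equal. Suppose each member is forced to equal at least a $\rho$ fraction of the members of another indexed family. A maximal collection with disjoint sets of such indices shows that the size is at most $1/\rho$. An affine map is determined by two pairs. Hence a family of affine maps, each with $\gtrsim n$ forced pairs, has size $\lesssim n^2$.

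\claim{Claim}There is a set $\mathcal P$ of $\gtrsim n^4$ pairs $(\ell,\ell')$ such that, for each fixed $j$, the products of $j$ maps $(\ell\ell'^{-1})^{\pm1}$ with $(\ell,\ell')\in\mathcal P$ form a family of size $\lesssim n^2$.

\smallskip\noindent\emph{Proof of Claim.} Call two maps \emph{compatible} if the images of their partial injections share at least $n^{1-C_0\eta}$ elements, where $C_0$ is a large constant. The maps $\ell^{-1}\ell'$ for compatible pairs form a family of size $\lesssim n^2$; fix a corresponding partition. Keep only the maps whose image contains a random element of $N$. For some choice, at least $n^{2-3\eta}$ maps and at most $n^{4-(C_0-3)\eta}$ incompatible pairs remain.

By Cauchy--Schwarz, $\gtrsim n^4$ of the remaining pairs have domains sharing $\gtrsim n$ elements. Partition their maps $\ell\ell'^{-1}$ into $\lesssim n^2$ classes, and let $\mathcal P$ be the union of the classes with $\gtrsim n^2$ members. The constants in this paragraph do not depend on $C_0$. Within a class of either partition, $\ell$ and $\ell'$ determine each other.

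Represent each factor of a product by a random member of its class. The product becomes
\[
\ell_1(\ell_1'^{-1}\ell_2)\cdots(\ell_{j-1}'^{-1}\ell_j)\ell_j'^{-1}.
\]
For large $C_0$, all bracketed pairs are compatible in at least half of the choices. Record $\ell_1$, $\ell_j'$ and the classes of the brackets. The record determines the choice. Thus each product is forced to equal $\gtrsim n^{2j}$ of the $\lesssim n^{2j+2}$ records, which proves the claim.

\smallskip
Some $\ell'$ has $\gtrsim n^2$ partners $(p,q)$ in $\mathcal P$. Among them, two values $p_0,p_1$ each occur with $\gtrsim n$ values of $q$. Let $A$ be the set of $q$ occurring with $p_0$. Normalize by an affine change so that $\bar p_0=0$ and $\bar a_*=1$ for a fixed $a_*\in A$. The products in the claim include the dilations $u\mapsto\bar au$ for $a\in A$, and a nontrivial dilation about $\bar p_1$. A commutator is a translation by some $\tau\ne0$. Hence, for a fixed polynomial $f$, the maps
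\[
u\mapsto\bar a_0u+f(\bar a_1,\ldots,\bar a_l)\tau\qquad(a_i\in A)
\]
are products of bounded length. Different values of $a_0$ give different classes. So the family of terms $f(\bar a_1,\ldots,\bar a_l)$ has size $\lesssim n$.

Consider the ratios $(\bar a_1-\bar a_2)/(\bar a_3-\bar a_4)$ with $a_i\in A$ and $a_3\ne a_4$. A sum or product of two ratios has the form $f/g$, where $f,g$ are fixed polynomials and $g$ is a product of nonzero differences. For $a,a'\in A$, the terms $g\bar a-f\bar a'$ fall into $\lesssim n$ classes. Two pairs in one class show that $f/g$ is forced to equal a ratio, and by Cauchy--Schwarz it is forced to equal $\gtrsim n^3$ ratios. In particular, any two ratios are either forced to be equal or forced to be different. The classes of ratios thus form a finite ring $F$ without zero divisors, since each axiom can be checked in one realization. So $F$ is a field and $|F|\lesssim n$. Fix distinct $a_0,a_1\in A$. Let $\psi(b)=\infty$, and let $\psi(a)$ be the class of $(\bar a-\bar a_0)/(\bar a_1-\bar a_0)$.
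\end{proof}

\begin{lemma}\label{lem:field}
For a generic vertex $v$, the system $(N(v),\R)$ of Lemma~\ref{lem:real} has a definable chart of complexity $O(1)$ with $\delta(A)=1$ and $\delta(F)\leq1+\eps$.
\end{lemma}

\begin{proof}
Let $b,x$ be independent generic neighbours of $v$, and $p$ a generic neighbour of $x$. Let $(w,z)$ and $(y,\ell)$ be conjugates of $(v,x)$ over $(b,p)$. Let $(y',\ell',p',x')$ be a conjugate of $(y,\ell,p,x)$ over $(b,v,w,z)$. Put
\[
Z=(b,v,w,y',\ell'),\qquad Z^+=(Z,y,\ell),\qquad\tau=(x,p,z,p',x').
\]
The three paths from $b$ to $p$ have total dimension $7-O(\eps)$, and Lemma~\ref{lem:codegree} applies to every path of length two in their union. The same holds at $p'$. Hence $\delta(Z^+,\tau)\geq9-O(\eps)$, and each vertex of $\tau$ determines the others over $Z^+$, up to dimension zero. Since $Z^+$ spans a tree, its dimension is $8+O(\eps)$, and each vertex of $\tau$ has dimension $1-O(\eps)$ over it.

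Take conjugates $\tau_1,\tau_2$ of $\tau$ over $Z^+$. With centres $v,\ell,w,\ell',v$, the tracks $(b,y,b,y',b),\tau,\tau_1,\tau_2$ form a chain of four $O(\eps)$-good pairs. So the tuples $(b,x,x_1,x_2)$ and $(b,x',x_1',x_2')$ are related, in either direction and in any common order.

\claim{Claim}Some $v$-definable chart with $\delta(F)\leq1+O(\eps)$ contains every generic neighbour of $v$.

\smallskip\noindent\emph{Proof of Claim.} The configuration has dimension $11-O(\eps)$. By Lemma~\ref{lem:codegree} it has dimension zero over $(Z,x',x_1',x,x_1,x_2')$. Therefore
\[
\delta(x_1,x,x_2',x_2/v,b,x_1',x')\geq3-O(\eps).
\]
Thus Lemma~\ref{lem:chart} applies, with $\eta=O(\eps)$, to every $(v,b)$-definable set $U$ containing $x$. For each $b\in N(v)$, definably choose a maximal disjoint family of sets $A_{b,j}$ satisfying its conclusion. There are at most $d^{O(\eps)}$ indices $j$. By maximality, whenever $b,x$ are independent generic neighbours of $v$, some $A_{b,j}$ contains $x$.

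Fix such a pair $b_0,x$, with $x\in A_0=A_{b_0,j_0}$. For every generic $b$ we have $x\in A_{b,j}$ for some $j$, and $\delta(x/v,b,b_0,j,j_0)\geq1-O(\eps)$. Hence $|A_{b,j}\cap A_0|\geq d^{3/4}$.

Every $b\notin A_0$ with such an intersection can be added to the chart on $A_0$. Indeed, fix $a_1$ in the intersection. Pigeonholing in the field of $A_{b,j}$ gives different pairs $(a_2,a_3)$ and $(a_2',a_3')$ in the intersection for which $[b,a_1,a_2,a_3]=[b,a_1,a_2',a_3']$ is forced. With $a_1$ at infinity, this says that $b$ is the unique finite fixed point of the affine map taking $(a_2,a_3)$ to $(a_2',a_3')$. That is a fixed rational function of five elements of $A_0$, and we use it to define $\psi(b)$.

The enlarged chart has complexity $O(1)$, and its complement in $N(v)$ has dimension less than one. A largest chart with the same bounds on its complexity and field is $v$-definable. This proves the claim.

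\smallskip
Use this chart, normalized so that $\psi(b)=\infty$, and put $f=\delta(F)$. The points $P=(\psi x,\psi x')$ and $P_i=(\psi x_i,\psi x_i')$ lie on one line $\Lambda$ of $F^2$, which is determined by $P_1,P_2$. By independence,
\[
I(P;\Lambda/Z)\leq I(\tau;y,\ell/Z)\leq2-\delta(y,\ell/b,p)\leq1+\eps.
\]
We have $\delta(P/\Lambda,Z)\geq1-O(\eps)$. Lemma~\ref{lem:codegree} gives $\delta(P,P_1/Z)\geq4-O(\eps)$, and so $\delta(\Lambda/P,Z)\geq4-3f-O(\eps)\geq1-O(\eps)$.

Between $n_1$ points and $n_2$ lines of $F^2$ there are at most $n_1n_2/|F|+\sqrt{|F|n_1n_2}$ incidences \cite{Vi}. Thus either $I(P;\Lambda/Z)\geq f$, or $\delta(P/\Lambda,Z)+\delta(\Lambda/P,Z)\leq f$. The second alternative has just been excluded, so $f\leq1+\eps$.
\end{proof}

\subsection{The order of the field}

We now work with other ultraproducts. \emph{Internal} means given by an ultraproduct of objects in the factors, and $o(h)$ denotes an infinitesimal multiple of $h$. We use the following results.
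\begin{enumerate}
\item[(a)] A subset $A$ of an $\F_2$-space with $|A+A|\leq K|A|$ is covered by at most $2K^{12}$ cosets of a subspace of size at most $|A|$ \cite{GGMT}.
\item[(b)] If a bilinear map over $\F_2$ vanishes with probability $2^{-\rho}$, then, on subspaces of codimension $O(\rho+1)$, its values span $O(\rho+1)$ dimensions. This is the comparison of slice rank with analytic rank \cite{AKZ,La}.
\item[(c)] For a finite-dimensional subspace $V$ of a field extension, the span $V^2$ of all products satisfies $\dim V^2\geq2\dim V-\dim\operatorname{Stab}(V^2)$ \cite{HLX,BSZ}.
\item[(d)] On a curve of genus $g$, the section ring of a divisor of degree at least $3g+4$ is generated in degree one, with quadratic relations \cite{Mu}.
\end{enumerate}

The first step below uses the decomposition $\xi=\xi_0^2+t\xi_1^2$, as in Christol's theorem \cite{Ch}. The second is a form of Castelnuovo's hyperplane section argument; compare \cite{BCZ}.

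\begin{lemma}\label{lem:poly}
Let $F$ be an infinite ultraproduct of finite fields, embedded as an abstract field in an ultraproduct of the fields $E_0$. Put $h=\frac17\log_2|F|$. Suppose that an internal set $\Sigma'\subseteq F^7$ has size at least $2^{h-o(h)}$ and lies in the ultraproduct of the sets $\Sigma$. Then $|\Sigma'|\leq2^h$, and some internal power of two lies between $h-o(h)$ and $\frac43h+o(h)$.
\end{lemma}

\begin{proof}
Regard the elements of $F$ as polynomials of degree less than $7s$ in an ultrapower $\mathcal O^*$ of $\F_2[t]$. Degree need not be an internal function on $F$. The elements $t$ and $w=t^s$ lie in $F$, and so does $w^{1/8}$, since $F$ is perfect. Let $A$ be the set of first coordinates of $\Sigma'$, together with $0$ and $1$, and put $B=A+A$. Differentiation and substitution of $g_1,g_2$ are internal maps $B\to F$.

If an internal set $X\subseteq F$ has all degrees less than $\mu s$, where $\mu\in\{1,\frac74,2\}$, then
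\begin{equation}\label{eq:count}
|X|\leq2^{\mu h+o(h)}.
\end{equation}
For $\mu=1,\frac74$, the sum of the $7/\mu$ sets $t^{i\mu s}X$ is direct, and the error term is zero. For $\mu=2$, use the direct sum $X+w^2A+\cdots+w^6A$. In particular $|\Sigma'|\leq2^h$.

Let $\mathcal P$ consist of the elements of $F$ of degree at most $3s/4$, and $\mathcal P_0$ of those of degree at most $s/4$. Suppose $B_0\subseteq A+a_0$ is internal, where $a_0\in A$ and $|B_0|=2^{h-o(h)}$. For $\xi\in\mathcal P$, the map $(b,b')\mapsto b+\xi b'$ is not injective on $B_0^2$, by \eqref{eq:count}. Hence
\begin{equation}\label{eq:ratio}
\text{every element of $\mathcal P$ is a ratio of two elements of $B_0+B_0$.}
\end{equation}
Thus $\mathcal P$ lies in the internal set $Q$ of ratios of elements of $B$.

For elements of $Q$, the \emph{basic relations}
\[
\xi+\xi'=\zeta,\qquad\xi\xi'=\zeta,\qquad\xi^2+t\xi'^2=\zeta
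\]
hold in $F$ exactly when they hold for the corresponding rational functions, because clearing denominators gives degree less than $7s$. Differentiation and the two substitutions extend internally to $Q$. For $\xi\in B\cup\mathcal P$, the components in $\xi=\xi_0^2+t\xi_1^2$ are obtained internally from $\xi_1^2=d\xi/dt$, and they lie in $\mathcal P$.

Let $\mathcal O\subseteq\mathcal O^*$ consist of the sums $\sum_{l<2^i}t^l\xi_l^{2^i}$, with $i$ a standard integer and $\xi_l\in\mathcal P_0$. For $\xi,\xi'\in\mathcal P_0$, the components of $\xi$, $\xi\xi'$ and $t\xi\xi'$ lie in $\mathcal P_0$. So $\mathcal O$ is a ring containing $B$ and $\mathcal P$. The basic relations reduce any polynomial in $t$ and $\mathcal P_0$ to the displayed form, and such a sum vanishes only when all $\xi_l$ do. Consequently, a unital map from $Q$ to a ring that preserves the basic relations extends to a homomorphism on $\mathcal O_B=\mathcal O[1/b:0\ne b\in B]$. Moreover, every element of $\mathcal O_B$ is uniquely of the form $\xi_0^2+t\xi_1^2$ with $\xi_0,\xi_1\in\mathcal O_B$.

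\claim{Claim 1}The fraction field $\mathcal K$ of $\mathcal O$ embeds in an internal function field $\mathcal F$ of one variable over a finite field. The embedding is internal on $Q$, and $\mathcal F$ is internally generated by $Q$.

\smallskip\noindent\emph{Proof of Claim 1.} Let $\Phi:Q\to F[z]/(z^N)$ be internal and unital, preserve the basic relations, and satisfy $\Phi(t)=t+z$. Squaring is a homomorphism $F[z]/(z^N)\to F[z]/(z^{2N})$. So
\[
\xi_0^2+t\xi_1^2\longmapsto\Phi(\xi_0)^2+(t+z)\Phi(\xi_1)^2
\]
is a homomorphism $\mathcal O_B\to F[z]/(z^{2N})$ lifting $\Phi$. It is internal on $B$, and hence on $Q$. Starting with the inclusion at $N=1$, internal induction gives such a map $\Phi:Q\to F[[z]]$.

This map is injective on $Q$. Since $t+z$ is not a square in $F((z))$, its extension is injective on $\mathcal O$. Let $\mathcal F$ be the field internally generated by $\Phi(Q)$. It is internally finitely generated, contains the transcendental element $t+z$, and has degree two over its subfield of squares. So it has transcendence degree one, proving Claim 1.

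\smallskip
From now on, regard $\mathcal K$ as a subfield of $\mathcal F$. Write $\operatorname{Deg}$ for the degree of a divisor or function of $\mathcal F$, measured over $\F_2$, and $\mathcal L(\Delta)$ for a Riemann--Roch space.

\claim{Claim 2}The field $\mathcal F$ has genus $o(h)$ and constant field $\F_2$. Every element with $\operatorname{Deg}\leq h/2$ lies in $Q$, and $h-o(h)\leq\operatorname{Deg}w\leq\frac43h+o(h)$.

\smallskip\noindent\emph{Proof of Claim 2.} By \eqref{eq:count} and (a), a coset of a subspace $V_1$ of dimension $h-o(h)$ contains a subset $A_1\subseteq A$ of size $2^{h-o(h)}$. The set $A_1+wA_1$ has size $2^{2h-o(h)}$ and lies in a coset of $V_2=V_1+wV_1$. Applying \eqref{eq:count} to $B\cdot B+A_1+wA_1$ shows that the products $B\cdot B$ meet only $2^{o(h)}$ cosets of $V_2$. Thus multiplication $V_1\times V_1\to\mathcal F/V_2$ takes some value with probability $2^{-o(h)}$. For a bilinear map, zero is a most likely value. By (b), there is $V\subseteq V_1$ with
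\[
n=\dim V=h-o(h),\qquad\dim V^2\leq2h+o(h).
\]
Choose $B_0=(A+a_0)\cap V$ of size $2^{h-o(h)}$, with $a_0\in A$. By \eqref{eq:ratio}, the ratios of elements of $V$ generate $\mathcal F$. By \eqref{eq:count}, for every standard $N$,
\begin{equation}\label{eq:shift}
\dim(V+tV+\cdots+t^NV)\leq2h.
\end{equation}

Let $\Delta$ be the least divisor with $V\subseteq\mathcal L(\Delta)$, and $v_1,\ldots,v_n$ a basis of $V$. Extend scalars to $\Omega_0=\F_2(c_1,\ldots,c_n)$, with indeterminates $c_i$, and put $a=\sum c_iv_i$. The divisor $(a)+\Delta$ is a single point, with residue field $\Omega=\mathcal F(c_2,\ldots,c_n)$ and $[\Omega:\Omega_0]=\operatorname{Deg}\Delta$.

Let $\bar V$ be the image of $V\otimes\Omega_0$ in $\Omega$. The kernel consists of constant multiples of $a$. Its translates by $1,t,\ldots,t^N$ form a direct sum, so it has dimension $o(h)$ by \eqref{eq:shift}. Also $aV$ vanishes at the point. Hence
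\[
\dim\bar V\geq h-o(h),\qquad\dim\bar V^2\leq\dim V^2-n\leq h+o(h).
\]
By (c), $\bar V^2$ is one-dimensional over its stabilizer field. That field contains every $v_i/v_1$, so it is $\Omega$. We conclude that $\operatorname{Deg}\Delta\leq h+o(h)$.

By \eqref{eq:ratio}, every element of $\mathcal P$ has $\operatorname{Deg}\leq\operatorname{Deg}\Delta$. Applied to $w^{3/4}$, this gives the upper bound for $\operatorname{Deg}w$. Applied to the powers $t^N$, it gives $\operatorname{Deg}t=o(h)$, so the constant field $\mathcal F_0$ has degree $o(h)$ over $\F_2$. For every $\xi\in\mathcal F$, the set $B_0+\xi B_0$ lies in $\mathcal L(\Delta+(\xi)_\infty)$, which has dimension at most $h+\operatorname{Deg}\xi+o(h)$. For $\xi=w$ the sum is direct, giving the lower bound for $\operatorname{Deg}w$. If $\operatorname{Deg}\xi\leq h/2$, the sum is not direct, so $\xi\in Q$. Since $\dim\mathcal L(\Delta)\geq h-o(h)$, the theorems of Clifford and Riemann--Roch give genus $o(h)$.

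Finally, $\mathcal F_0\subseteq Q$, so $\mathcal F_0$ embeds in an ultrapower of $\F_2(t)$. There $\F_2$ is algebraically closed, and $y^2+y=x^3$ has only constant solutions by L\"uroth's theorem. The first fact excludes finite fields other than $\F_2$. The second excludes infinite ultraproducts of finite fields, by Hasse's bound. This proves Claim 2.

\smallskip
Substitution of $g_i$ maps $\mathcal P_0$ into $\mathcal P$. It therefore defines an endomorphism $\phi_i$ of $\mathcal K$, and the resulting map $Q\to\mathcal F$ is internal. Put $\tau=w^{1/8}$. Since $s$ is a power of two,
\[
\phi_1(\tau)=\tau^3,\qquad\phi_2(\tau+1)=(\tau+1)^3.
\]
Let $\Delta_0$ be the pole divisor of $\tau$. By Claim 2, it satisfies the hypothesis of (d), and $\mathcal L(2\Delta_0)\subseteq Q$. So the restriction of $\phi_i$ to $\mathcal L(\Delta_0)$ extends to an internal homomorphism from the ring $\bigcup_l\mathcal L(l\Delta_0)$ to $\mathcal F$. As the image of $\tau$ is not constant, this comes from a self-map of the curve. By the displayed equations both self-maps have degree three, so they are separable.

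The zeros of $\tau$ form a finite set equal to its own preimage under the first map, and so do the poles. All these points are therefore totally ramified. If there are $N\geq2$ of them over $\bar\F_2$, the Riemann--Hurwitz formula gives $2g-2\geq3(2g-2)+2N$. Thus $g=0$, and $\tau$ has one zero and one pole. So $\tau=u^l$ over $\bar\F_2$, for a coordinate $u$. The second map shows in the same way that $u^l+1$ has a single zero. Hence $l$ is a power of two, and so is $\operatorname{Deg}w=8l$.
\end{proof}

\begin{lemma}\label{lem:size}
For every $\kappa$ there is an $m$ with the following property. If a chart of complexity $\kappa$ in an $m$-realizable system has $|A|\geq m$ and $|A|\geq|F|^{\gamma-1/m}$, then $|A|\leq|F|^\gamma$ and, for some integer $j$,
\[
0.74\cdot2^j\leq\frac{\log_2|F|}{7D}\leq1.01\cdot2^j.
\]
\end{lemma}

\begin{proof}
Otherwise take an ultraproduct of counterexamples with $m\to\infty$, and write $q=|F|$. Every finite subset of the limiting system has a realization. A second ultraproduct, indexed by the finite subsets, realizes the whole system in an ultraproduct $S$ of the sets $S_s$. Write $K\supseteq K_0$ for the ultraproducts of $E\supseteq E_0$. Lemma~\ref{lem:set} holds for $S$. The terms $\langle\xi\rangle$ embed $F$ in $K$. Identifying $A$ with $\psi(A)$, we have $gA\subseteq S$ for some $g\in\mathrm{PGL}_2(K)$.

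\claim{Claim}No internal subset $A'\subseteq A$ of positive standard density is covered by finitely many sublines.

\smallskip\noindent\emph{Proof of Claim.} Otherwise $gA'$ meets finitely many cosets of $W$, by Lemma~\ref{lem:set}(i). The $600$-tuples of distinct points of $\PP(F)$ form at most $q^{597}$ orbits under $\mathrm{PGL}_2(F)$, and $600(1-\gamma)<1/2$. So some tuple has at least $q^2$ images in $A'$. Infinitely many of them have the same first point and, after applying $g$, lie in the same cosets. This contradicts Lemma~\ref{lem:set}(ii) and proves the claim.

\smallskip
By the same orbit count and \eqref{eq:gamma}, at least half of the $k$-tuples in $A$ have $q^{4/(7D)-o(1)}$ or more images in $A$. By the claim we can choose such a tuple $X$, one point at a time, with no four points on a subline. Let $\mathcal M=\{\mu\in\mathrm{PGL}_2(F):\mu X\subseteq A\}$. By Lemma~\ref{lem:set}(iii), the sets $g\mu X$ together meet at most $T$ cosets of $W$. Part (ii) now has two consequences.

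First, $Y=\{\mu x_1:\mu\in\mathcal M\}$ has size at least $q^{4/(7D)-o(1)}$. Second, for some distinct $\mu,\mu'\in\mathcal M$, the maps $g\mu$ and $g\mu'$ differ by a translation by a nonzero $\omega\in W$. Thus $\mu'\mu^{-1}$ is an involution in $\mathrm{PGL}_2(F)$. After a change of coordinate over $F$, it is $\xi\mapsto\xi+1$. Then $g(\xi)=\omega\xi+\beta$, and $Y\subseteq F$ is covered by $T$ cosets of $K_0$.

By the claim, $F\not\subseteq K_0$. Since $D$ is prime, $F$ contains a basis $e_1,\ldots,e_D$ of $K$ over $K_0$. We show that $F_0=F\cap K_0$ is the internal set of those $\xi\in F$ for which the map $(y,y')\mapsto y+\xi y'$ on $Y^2$ has a fibre larger than $T^2$. Such a fibre contains two pairs lying in the same pair of cosets, so $\xi\in K_0$. Conversely, let $\xi\in F_0$. The map $Y^{2D}\to F$ given by $\sum e_i(y_i+\xi y_i')$ has an infinite fibre, since $|Y|^{2D}\geq q^{8/7-o(1)}$. On an infinite part of this fibre all the cosets are fixed, and then each $y_i+\xi y_i'$ is constant. One of these gives an infinite fibre on $Y^2$.

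Since $|F_0|\geq|Y|/T$, the extension $F/F_0$ is finite, and hence cyclic. It follows that $[F:F_0]=[FK_0:K_0]=D$. The minimal polynomial of $\lambda$ is irreducible over $F_0$, so it splits in $F$. Thus the coordinates $(x_0,u,y,z)$ are internal on $F$, with values in $F_0$.

On $A$, the coordinate $y$ is determined by $(x_0,u,z)$. Fix the most frequent value of $(x_0,z)$, and translate the corresponding set of values of $u$ so that it contains zero. We obtain an internal set $\Sigma'\subseteq F_0^7$ with
\[
\omega\Sigma'\subseteq\Sigma,\qquad|\Sigma'|\geq|A|/|F_0|^{D-c-7}\geq|F_0|^{1/7-o(1)}.
\]
A nonzero $(\xi_1,\xi_2,\ldots)\in\Sigma'$ satisfies $\omega\xi_2=(\omega\xi_1)^2\ne0$, so $\omega\in F_0$. Lemma~\ref{lem:poly}, applied to $F_0$ and $\omega\Sigma'$, gives both conclusions in the ultraproduct. This is a contradiction.
\end{proof}

\subsection{Completion of the upper bounds}

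\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:precise}]
Choose $m$ large enough for Section~3.4, and for Lemma~\ref{lem:size} with the complexity given by Lemma~\ref{lem:field}. This fixes $H$.

Let $\beta$ be sufficiently close to $\alpha$, so that $\beta=1+1/(2+\eps)$ with $0<\eps\leq\eps_0$. Suppose that $H$-free graphs with $n$ vertices and $e\geq n^\beta$ edges exist for infinitely many $n$. We regularize them in the manner of Erd\H os and Simonovits \cite{ES}. Take a subgraph with $n'$ vertices and $e'$ edges that maximizes $e'/n'^{1.1}$. Then
\begin{equation}\label{eq:reg}
e'\geq n^\beta(n'/n)^{1.1}\geq n'^{\beta},
\end{equation}
and $n'\to\infty$. For a large constant $K$, the $\lceil n'/K\rceil$ vertices of highest degree meet fewer than half of the edges. Otherwise some $3n'/K$ vertices would span at least $e'/(2K)$ edges, contradicting maximality. Delete these vertices, and then repeatedly delete vertices of degree less than $e'/(4n')$. A random bipartition and a random choice of edges now give a bipartite subgraph with $\Theta(n')$ vertices and all degrees $\Theta(n'^{\beta-1})$.

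Lemma~\ref{lem:field} applies to these subgraphs. Along a subsequence, we obtain charts in $m$-realizable systems with
\begin{equation}\label{eq:final}
|A|\geq n'^{\,\beta-1-o(1)},\qquad|F|\leq n'^{\,2-\beta+o(1)}.
\end{equation}
Note that $\alpha-1=\gamma(2-\alpha)$. If $\beta>\alpha$, then \eqref{eq:final} gives $|A|>|F|^\gamma$, contrary to Lemma~\ref{lem:size}. Hence $\ex(n,H)\leq n^{\alpha+o(1)}$.

Now let $\beta=\alpha-\eta$, where $\eta>0$ is sufficiently small. By \eqref{eq:reg} and the bound $e'\leq n'^{\alpha+o(1)}$, we have $n'\geq n^{1-O(\eta)}$. By \eqref{eq:final}, $|A|\geq|F|^{\gamma-O(\eta)}$, so Lemma~\ref{lem:size} applies. Its first conclusion, with \eqref{eq:final}, gives $\log|F|=(2-\alpha+O(\eta))\log n$. Since $2-\alpha=1/(1+\gamma)$, its second conclusion gives
\[
0.73\cdot2^i\leq\log_Cn\leq1.02\cdot2^i
\]
for some integer $i$. This is impossible when $1.1\cdot2^j\leq\log_Cn\leq1.4\cdot2^j$. So only finitely many $n$ in these intervals have $\ex(n,H)\geq n^{\alpha-\eta}$.

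With the lower bound of Section~2, this proves Theorem~\ref{thm:precise}. The upper limit in Theorem~\ref{thm:main} is therefore $\alpha$, and the lower limit is at most $\alpha-\eta$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} T. Adamczewski and T. F. Bloom, FrontierMath Erd\H os, arXiv:2609.25050.
\bibitem{AKZ} K. Adiprasito, D. Kazhdan and T. Ziegler, On the Schmidt and analytic ranks for trilinear forms, arXiv:2102.03659.
\bibitem{BCZ} C. Bachoc, A. Couvreur and G. Z\'emor, Towards a function field version of Freiman's theorem, \emph{Algebr. Comb.} 1 (2018).
\bibitem{BSZ} C. Bachoc, O. Serra and G. Z\'emor, Revisiting Kneser's theorem for field extensions, \emph{Combinatorica} 38 (2018).
\bibitem{BB} M. Bays and E. Breuillard, Projective geometries arising from Elekes--Szab\'o problems, arXiv:1806.03422.
\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, A sum-product estimate in finite fields, and applications, \emph{Geom. Funct. Anal.} 14 (2004).
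\bibitem{BC} B. Bukh and D. Conlon, Rational exponents in extremal graph theory, \emph{J. Eur. Math. Soc.} 20 (2018).
\bibitem{Ch} G. Christol, Ensembles presque p\'eriodiques $k$-reconnaissables, \emph{Theoret. Comput. Sci.} 9 (1979).
\bibitem{CJ} D. Conlon, O. Janzer, T. Jiang, J. Kim, J. Lee, H. Liu, S. Longbrake and L. Yepremyan, A proof of the rational exponents conjecture, arXiv:2610.18713.
\bibitem{ES} P. Erd\H os and M. Simonovits, Some extremal problems in graph theory, in \emph{Combinatorial Theory and its Applications I}, North-Holland, 1970.
\bibitem{FoS} J. Fox and B. Sudakov, Dependent random choice, \emph{Random Structures Algorithms} 38 (2011).
\bibitem{FG} Z. F\"uredi and D. Gerbner, Hypergraphs without exponents, arXiv:1906.06657.
\bibitem{FS} Z. F\"uredi and M. Simonovits, The history of degenerate (bipartite) extremal graph problems, arXiv:1306.5167.
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton, \emph{Ann. of Math.} 201 (2025).
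\bibitem{HLX} X.-D. Hou, K. H. Leung and Q. Xiang, A generalization of an addition theorem of Kneser, \emph{J. Number Theory} 97 (2002).
\bibitem{Hr} E. Hrushovski, On pseudo-finite dimensions, \emph{Notre Dame J. Form. Log.} 54 (2013).
\bibitem{Ja} O. Janzer, Rainbow Tur\'an number of even cycles, repeated patterns and blow-ups of cycles, \emph{Israel J. Math.} 253 (2023).
\bibitem{JS} O. Janzer and B. Sudakov, On the Tur\'an number of the hypercube, \emph{Forum Math. Sigma} 12 (2024).
\bibitem{La} A. Lampert, Slice rank and analytic rank for trilinear forms, preprint, 2024.
\bibitem{Mu} D. Mumford, Varieties defined by quadratic equations, in \emph{Questions on Algebraic Varieties}, Cremonese, 1970.
\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi, Triple systems with no six points carrying three triangles, in \emph{Combinatorics (Keszthely, 1976)}, North-Holland, 1978.
\bibitem{SY} Q. Sun and L.-T. Yuan, On the Tur\'an number of the Cartesian product of two stars, arXiv:2610.39486.
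\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem{Vi} L. A. Vinh, The Szemer\'edi--Trotter type theorem and the sum-product estimate in finite fields, \emph{European J. Combin.} 32 (2011).
\end{thebibliography}
\end{document}
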